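\documentclass{amsart}
\usepackage{amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\F}{{\mathbb{F}}}
\newcommand{\OO}{{\mathcal{O}}}
\newcommand{\DD}{{\mathcal{D}}}
\newcommand{\NN}{{\mathcal{N}}}
\newcommand{\LL}{{\mathcal{L}}}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Torsion in class groups of function fields]{Torsion in class groups of function fields of arbitrary gonality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a function field of genus $g\geq 2$ over $\F_q$ with class number $h$, and let $h_n$ be the number of divisor classes killed by $n$. We prove that $h_n\leq (100qg^2)^{n+3}q^{-g/n}h$. For every $n$ this saves a fixed power of the class number for all fields of large genus, with no condition on the gonality or on the characteristic.
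\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a global function field with full constant field $\F_q$, characteristic $p$ and genus $g\geq 2$. Let $\Cl(F)$ be its group of divisor classes of degree zero, and put
$$h:=|\Cl(F)|,\qquad h_n:=|\Cl(F)[n]|\quad (n\geq 1).$$
The gonality $\gamma$ of $F$ is the least degree of a non-constant function. Trivially $h_n\leq h$ and $h_n\leq n^{2g}$. For a prime $\ell\nmid q-1$ one also has $h_\ell\leq \ell^g$ (see \cite{CCX}, Section 2.2, where the growth of $h_n$ with $g$ is studied because of its applications to codes and secret sharing). If $n$ is large compared with $q$, only the first of these bounds is of any use.

For number fields of degree $N$ and discriminant $\Delta$, Ellenberg and Venkatesh \cite{EV} improved the trivial bound by the factor $|\Delta|^{-1/(2n(N-1))+\varepsilon}$ under the Generalized Riemann Hypothesis. This was made unconditional in \cite{FSW}. For fixed $N$ the bound $|\Delta|^\varepsilon$ is conjectured, and a proof has been announced (see the report in \cite{TK}, Section 7). For function fields, Bhargava, Shankar, Taniguchi, Thorne, Tsimerman and Zhao (\cite{BST}, Theorem 7.1) proved
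\begin{equation}\label{bst}
h_2\leq \frac{q^{g+1}-1}{q-1}\qquad\mbox{and}\qquad h_2\ll_\gamma q^{(1-1/\gamma)g}.
\end{equation}
In \cite{GHL} there are further bounds for small gonality, for example for $h_3$ of hyperelliptic fields.

The subject of this note is the problem of saving a power of $h$ for all function fields at once. It is the analogue of treating all number fields without fixing the degree. The first bound in \eqref{bst} holds in this generality, but it concerns only $n=2$ and saves no power when $h=q^{g+o(g)}$. As far as we know, the problem was open whenever $q$ is too small for the trivial bounds to solve it. We solve it for all $q$ and $n$.

\begin{theorem}\label{th1}
For every function field $F/\F_q$ of genus $g\geq 2$ and every $n\geq 1$,
$$h_n\leq (100qg^2)^{n+3}\,q^{-g/n}\,h.$$
In particular, if $g\geq 7n(n+3)(8+2\log_2 g)$, then $h_n\leq h^{1-1/(3n)}$.
\end{theorem}

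\begin{theorem}\label{th2}
Fix $q$ and $n$, and put $\theta_q:=(\sqrt q-1)\log_q\frac{q}{q-1}$. As $F$ runs through all function fields over $\F_q$,
$$\limsup_{g\to\infty}\frac{\log_q h_n}{g}\leq 1-\frac1n+\theta_q.$$
\end{theorem}

Since $\theta_q\leq\sqrt2-1<1/2$, Theorem \ref{th2} lowers the exponent in the first bound of \eqref{bst} for every $q$. Table \ref{tab} gives some consequences for the $\ell$-rank. The previous bound listed there is the best one that follows from the trivial bounds, from \eqref{bst} and from Tsfasman's bound for $h$ (Lemma \ref{tsfasman}).

\begin{table}[h]
\begin{tabular}{c|c|c|c}
$\ell$ & $q$ & Previous bound & Theorem \ref{th2}\\
\hline
2 & 2 & 1     & 0.915\\
2 & 3 & 1.585 & 1.221\\
2 & 5 & 2     & 1.559\\
2 & 7 & 2     & 1.770\\
2 & 9 & 2     & 1.925\\
3 & 2 & 0.893 & 0.682\\
3 & 3 & 1     & 0.937\\
3 & 4 & 1.524 & 1.104\\
3 & 7 & 2     & 1.412
\end{tabular}
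\smallskip

\caption{Upper bounds for $\limsup \rk_\ell(\Cl(F))/g$, rounded up\label{tab}}
\end{table}

We note that $h_n$ can grow exponentially with $g$, so that a bound $q^{\varepsilon g}$ is false in this generality (Section \ref{large}). We do not know whether the constant $1/n$ is best possible for fixed $q$.

The classical argument goes back to Boyd and Kisilevsky \cite{BoKi} and Weinberger \cite{We}. It was used for function fields in \cite{MM} and for torsion subgroups in \cite{EV}. If $D\neq D'$ are effective divisors of degree $t$ and $nD\sim nD'$, then there is a non-constant function of degree at most $nt$. Whenever such functions can be excluded, the group $n\Cl(F)$, which has order $h/h_n$, is large. They are excluded for $t<\gamma/n$, and Castelnuovo's inequality excludes them for suitable $D,D'$ with $t$ up to about $g/(n\gamma)$. For $\gamma$ near $\sqrt g$ both ranges end near $\sqrt g/n$.

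Our proof does not exclude these functions. If $n\Cl(F)$ is much smaller than $q^t$, then there are so many of them that their expansions at a suitable place $P$ span $\OO_P/P^n$ (Sections \ref{local} and \ref{weil}). It follows that $nD$ is non-special for some $D$ of degree about $t$, and this requires $nt$ to be at least about $g$ (Section \ref{rr}). Functions with divisor divisible by $2$ in a Riemann--Roch space are also the basis of the proof of \eqref{bst}. Non-special multiples $pD$ were used by Re \cite{Re} to bound the genus in terms of the rank of the Cartier operator.

\section{Functions with divisor divisible by $n$}\label{local}

Until the end of Lemma \ref{degree} we assume that
\begin{equation}\label{ass}
1\leq n<g\quad\mbox{and}\quad \Cl(F)\mbox{ contains an element of order exactly }n.
\end{equation}
The general case will be reduced to this one. Let $k$ be the smallest positive integer with $q^k\geq 100g^2$. Then $2^{k-1}\leq q^{k-1}<100g^2\leq 2^{5g-1}$, so
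\begin{equation}\label{k}
10g\leq q^{k/2},\qquad q^k<100qg^2,\qquad k\leq 5g.
\end{equation}
Let $B_m$ be the number of places of $F$ of degree $m$. By \cite{St}, Corollary 5.2.10, we have $|mB_m-q^m|<(2+7g)q^{m/2}$. Together with \eqref{k} this gives
\begin{equation}\label{places}
kB_k>10g(3g-2)>2g-2.
\end{equation}
We consider the group
$$G:=\{f\in F^*:\ n\mid v_Q(f)\mbox{ for all places }Q\}.$$
It contains all $n$-th powers. The purpose of the first lemma is to include the case $p\mid n$, where all $n$-th powers have differential zero.

\begin{lemma}\label{place}
There are a place $P$ of degree $k$ and a function $u\in G$ such that $v_P(u)=0$ and $v_P(du)=0$.
\end{lemma}

\begin{proof}
Suppose that $p\nmid n$. By \eqref{places} there is a place $P$ of degree $k$. If $z$ is a local parameter at $P$, then $v_P(dz)=0$, and we can take $u=(1+z)^n$.

Now suppose that $p\mid n$. Let $E$ be a divisor whose class has order $n$, and write $nE=\dv(f)$. If $f$ were a $p$-th power, then $(n/p)E$ would be principal. Hence $df\neq 0$. All valuations of $f$ are divisible by $p$, so $df/f$ has no poles. Its divisor is therefore effective of degree $2g-2$, and by \eqref{places} some place $P$ of degree $k$ does not occur in it. Let $z$ be a local parameter at $P$ and put $u=fz^{-v_P(f)}$. Since $n\mid v_P(f)$, we have $u\in G$ and $du/u=df/f$.
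\end{proof}

From now on we fix $P$ and $u$ as in Lemma \ref{place}, and a local parameter $z$ at $P$. We also write $P$ for the maximal ideal of the valuation ring $\OO_P$. Expansion in powers of $z$ identifies the $\F_q$-algebra $\OO_P/P^n$ with $\F_{q^k}[z]/(z^n)$. Its dimension is $nk$.

\begin{lemma}\label{span}
There are $f_1,\ldots,f_{nk}\in G$ with $v_P(f_i)=0$ whose residues form a basis of $\OO_P/P^n$ over $\F_q$.
\end{lemma}

\begin{proof}
Let $R$ be the $\F_q$-span of the residues of the elements of $G\cap\OO_P^*$. These elements form a group, so $R$ is a subalgebra. We have to show that $R=\OO_P/P^n$.

The image of $R$ in the residue field $\F_{q^k}$ is a subfield which contains all $n$-th powers. Since $n<q^{k/2}$, it has at least $(q^k-1)/n>q^{k/2}-1$ non-zero elements. A proper subfield has at most $q^{k/2}-1$ non-zero elements. Thus every $\alpha\in\F_{q^k}$ is the constant term of some $r\in R$. From $q^k\geq n$ we get $r^{q^k}=\alpha$, hence $\F_{q^k}\subseteq R$.

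By Lemma \ref{place} we have $u=\alpha_0+\alpha_1z+\ldots$ with $\alpha_1\neq 0$. The elements $(u-\alpha_0)^j$ with $0\leq j<n$ lie in $R$, and they are a basis of $\OO_P/P^n$ over $\F_{q^k}$.
\end{proof}

\section{Using Weil bounds}\label{weil}

We need functions with divisor $nD'-nD$ and a prescribed residue modulo $P^n$. They are controlled by the following quotient of a ray class group. Let $\DD$ be the group of divisors in which $P$ does not occur, and put
$$\NN:=\{E\in\DD:\ nE=\dv(f)\mbox{ for some }f\equiv 1\bmod P^n\},\qquad A:=\DD/\NN.$$
The elements of $\NN$ have degree zero. Let $A_t$ be the set of classes of degree $t$ in $A$. The field $F$ has a divisor of degree one, and every divisor is equivalent to one in $\DD$. Hence every $A_t$ is a coset of $A_0$. We put $a:=|A_0|$.

\begin{lemma}\label{size}
We have $a\leq q^{nk}h/h_n$.
\end{lemma}

\begin{proof}
The map $E\mapsto nE$ induces a homomorphism $A_0\to n\Cl(F)$, and $|n\Cl(F)|=h/h_n$. For each class in the kernel choose a representative $E$ and a function $f$ with $nE=\dv(f)$. Then $f\in\OO_P^*$. If two classes give the same residue of $f$ modulo $P^n$, then they are equal by the definition of $\NN$. So the kernel has at most $q^{nk}$ elements.
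\end{proof}

Put $b:=2g-2+nk$. We use the Riemann hypothesis for Hecke $L$-series, due to Weil, in the following form (see \cite{Ro}, Chapter 9).

\begin{lemma}\label{rh}
Let $\chi$ be a character of $\DD$ of finite order. Assume that $\chi(\dv(f))=1$ for all $f\equiv 1\bmod P^n$, and that $\chi$ is non-trivial on the divisors of degree zero. Then for all $t\geq 1$,
$$\Biggl|\sum_{Q\neq P,\ \deg Q\mid t}\deg Q\cdot\chi(Q)^{t/\deg Q}\Biggr|\leq b\,q^{t/2}.$$
\end{lemma}

\begin{proof}
The conductor of $\chi$ is $eP$ with $0\leq e\leq n$. By Weil's theorem the $L$-series of the associated primitive character is a polynomial of degree $2g-2+ek$ whose inverse roots have absolute value $\sqrt q$. If $e=0$, removing the Euler factor at $P$ adds $k$ inverse roots of absolute value $1$. In all cases $\prod_{Q\neq P}(1-\chi(Q)T^{\deg Q})^{-1}$ is a polynomial with at most $b$ inverse roots, each of absolute value at most $\sqrt q$. The sum in the lemma is minus the sum of their $t$-th powers.
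\end{proof}

The usual variance argument now shows that almost all classes in $A_t$ are effective, as soon as $q^t$ is a little larger than $a$.

\begin{lemma}\label{cover}
Let $t\geq k$. The proportion of classes in $A_t$ which contain no effective divisor is at most $4ab^2q^{-t}$.
\end{lemma}

\begin{proof}
For $c\in A_t$ let $w(c)$ be the sum of $\deg Q$ over all places $Q\neq P$ such that $\deg Q\mid t$ and $(t/\deg Q)Q\in c$. Put $W:=\sum_{c\in A_t}w(c)$. The Hasse--Weil bound and \eqref{k} give
$$W\geq q^t-2gq^{t/2}-k\geq q^t-\frac{q^t}{5}-\frac{q^t}{40}\geq \frac{q^t}{2}.$$
Fix $c_1\in A_1$, and extend every character $\chi$ of $A_0$ to $A$ by $\chi(c_1)=1$. The group $\NN$ contains $\dv(f)$ for all $f\equiv 1\bmod P^n$. So Lemma \ref{rh} applies to every $\chi\neq 1$, and Parseval's identity yields
$$\sum_{c\in A_t}\Bigl(w(c)-\frac Wa\Bigr)^2=\frac1a\sum_{\chi\neq 1}\Biggl|\sum_{c\in A_t}w(c)\chi(c)\Biggr|^2\leq b^2q^t.$$
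Let $M$ be the number of classes in $A_t$ without an effective divisor. Each of them has $w(c)=0$. Hence $M(W/a)^2\leq b^2q^t$, and
$$\frac Ma\leq\frac{ab^2q^t}{W^2}\leq 4ab^2q^{-t}.\qedhere$$
\end{proof}

\section{Using the Riemann--Roch theorem}\label{rr}

For a divisor $D$ let $\LL(D)$ be its Riemann--Roch space, and let
$$\iota(D):=\dim\LL(D)-\deg D+g-1$$
be its index of speciality. This number depends only on the linear equivalence class of $D$, and it is zero for $\deg D>2g-2$.

Let $f_1,\ldots,f_{nk}$ be the functions of Lemma \ref{span}, and write $\dv(f_i)=nE_i$. The divisors $E_i$ lie in $\DD$ and have degree zero.

\begin{lemma}\label{step}
Let $D\in\DD$. Assume that for every $i$ the class of $D+E_i$ in $A$ contains an effective divisor. Then
$$\iota(nD-nP)=\iota(nD).$$
\end{lemma}

\begin{proof}
By assumption there are effective divisors $D_i\in\DD$ and functions $u_i\equiv 1\bmod P^n$ with $\dv(u_i)=n(D_i-D-E_i)$. Then
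$$\dv(u_if_i)=nD_i-nD\geq -nD,$$
so $u_if_i\in\LL(nD)$. Moreover $u_if_i\equiv f_i\bmod P^n$. By Lemma \ref{span} the residue map $\LL(nD)\to\OO_P/P^n$ is therefore surjective. Its kernel is $\LL(nD-nP)$. Thus
$$\dim\LL(nD)-\dim\LL(nD-nP)=nk=\deg(nP),$$
which is the assertion.
\end{proof}

We apply this lemma along an infinite sequence of divisors. This is possible because the proportions in Lemma \ref{cover} decrease geometrically with the degree.

\begin{lemma}\label{degree}
Let $t\geq k$ be an integer with $q^t>8nkab^2$. Then $n(t-k)\geq g-1$.
\end{lemma}

\begin{proof}
The divisor $Z:=P-\dv(z)$ lies in $\DD$, has degree $k$, and is linearly equivalent to $P$. For $1\leq i\leq nk$ and $j\geq 0$ let $S_{ij}$ be the set of $c\in A_t$ such that the class $c+jZ+E_i$ contains no effective divisor. Translation by $jZ+E_i$ is a bijection from $A_t$ to $A_{t+jk}$. By Lemma \ref{cover},
$$\sum_{i=1}^{nk}\sum_{j\geq 0}\frac{|S_{ij}|}{a}\leq 4nkab^2q^{-t}\sum_{j\geq 0}q^{-jk}\leq 8nkab^2q^{-t}<1.$$
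So there is a divisor $D\in\DD$ of degree $t$ whose class lies in none of the sets $S_{ij}$. Lemma \ref{step} applies to $D+jZ$ for every $j\geq 0$. Since $Z\sim P$, we obtain
$$\iota(nD-nP)=\iota(nD)=\iota(nD+nP)=\iota(nD+2nP)=\ldots$$
The degrees tend to infinity, so all these numbers are zero. In particular
$$0\leq\dim\LL(nD-nP)=n(t-k)+1-g.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Let $m$ be the exponent of $\Cl(F)[n]$. Then $m\leq n$ and $h_m=h_n$, and $\Cl(F)$ contains an element of order $m$. The right hand side of the first inequality increases with $n$, so in proving it we may assume that $m=n$. For $n\geq g$ the inequality follows from $h_n\leq h$. Thus we may assume \eqref{ass}.

Let $t$ be the smallest integer with
$$q^t>8nkb^2q^{nk}\,h/h_n.$$
Then $t>k$, and $q^t>8nkab^2$ by Lemma \ref{size}. Lemma \ref{degree} gives $g/n\leq t-k+1\leq t$. By the minimality of $t$,
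$$q^{g/n}\leq q^t\leq 8qnkb^2q^{nk}\,h/h_n.$$
From \eqref{k} and $n<g$ we get $nk\leq 5g^2$ and $b\leq 6g^2$, hence
$$8qnkb^2\leq 1440qg^6\leq (100qg^2)^3,\qquad q^{nk}\leq(100qg^2)^n.$$
This proves the first inequality for all $n$.

Now let $n$ be any positive integer with $g\geq 7n(n+3)(8+2\log_2g)$. Since $100qg^2\leq q^{8+2\log_2g}$, the first inequality gives $h_n\leq q^{-6g/(7n)}h$. On the other hand
$$h\leq(\sqrt q+1)^{2g}\leq q^{2.55g},$$
because $\log_q(\sqrt q+1)\leq\log_2(\sqrt2+1)<1.275$. As $2.55/3<6/7$, we conclude that $h_n\leq h^{1-1/(3n)}$.
\end{proof}

\section{Bounds depending only on the genus}

For unbounded gonality $h$ can be exponentially larger than $q^g$. The following bound is due to Tsfasman \cite{Ts} (see also \cite{TV}).

\begin{lemma}\label{tsfasman}
For fixed $q$ we have $\limsup_{g\to\infty}(\log_qh)/g\leq 1+\theta_q$.
\end{lemma}

\begin{proof}
Every sequence of fields with $g\to\infty$ has a subsequence along which all the limits $\beta_m=\lim B_m/g$ exist. For such a subsequence it is proved in \cite{Ts}, \cite{TV} that
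$$\sum_{m\geq 1}\frac{m\beta_m}{q^{m/2}-1}\leq 1,\qquad \lim\frac{\log_qh}{g}=1+\sum_{m\geq 1}\beta_m\log_q\frac{q^m}{q^m-1}.$$
It remains to note that for $m\geq 2$,
$$\frac{q^{m/2}-1}{m}\log\frac{q^m}{q^m-1}\leq\frac{1}{2(q+1)}\leq\frac{\sqrt q-1}{q}\leq(\sqrt q-1)\log\frac{q}{q-1}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
By Theorem \ref{th1} we have $\log_qh_n\leq\log_qh-g/n+O_n(\log g)$. Now apply Lemma \ref{tsfasman}.
\end{proof}

We have $\theta_2=\sqrt2-1$. For $q\geq 3$ we have $\theta_q\leq 1/((\sqrt q+1)\log q)<0.34$. This gives the inequality $\theta_q\leq\sqrt2-1$ used in the introduction.

\smallskip
{\bf Example.} For $q=3$ the first bound in \eqref{bst} is $h_2\ll 3^g$. Theorem \ref{th2} gives $h_2\ll 2.34^g$ for all function fields over $\F_3$. For $q=5,7,9$ the first bound in \eqref{bst} is weaker than the trivial bound $4^g$, whereas Theorem \ref{th2} gives $h_2\ll 2.95^g$, $3.42^g$ and $3.80^g$, respectively.

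\section{Fields with large torsion}\label{large}

Two standard constructions show in which respects Theorem \ref{th1} cannot be improved. They are not used in the proofs above.

\begin{remark}
A bound which is uniform in $q$ and $n$ must contain a factor of size at least $q^{(n-3)/2}$ in place of $(100qg^2)^{n+3}$. Let $q=r^2$ with $r\geq 3$, and let $F$ be the Hermitian function field $y^r+y=x^{r+1}$. Then $g=r(r-1)/2$, and $\Cl(F)$ is killed by $n=r+1$ (see \cite{RS}). Hence $h_n=h$, while $g/n>(n-3)/2$.
\end{remark}

\begin{remark}
For fixed odd $q$, genus theory shows that $h_2$ can be exponential in $g$. By a theorem of Serre \cite{Se} there are $c>0$ and fields $F_0/\F_q$ of arbitrarily large genus $g_0$ which have $N=\lceil cg_0\rceil$ places $P_1,\ldots,P_N$ of degree one. For large $g_0$ there is a place $Q$ of degree $2g_0$. By the Riemann--Roch theorem some $f\in\LL(Q+P_1+\ldots+P_N)$ has a simple pole at every $P_i$. The field $F=F_0(\sqrt f)$ has constant field $\F_q$, and its genus satisfies $g_0\leq g\ll g_0$ by the Hurwitz formula.

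Let $P_i'$ be the place of $F$ above $P_i$. The divisors $2(P_i'-P_1')$ come from $F_0$. Suppose that $I\subseteq\{2,\ldots,N\}$ and that $\sum_{i\in I}(P_i'-P_1')-\dv(x)$ comes from $F_0$ for some $x\in F^*$. Then $\dv(x)$ is Galois invariant, so the conjugate of $x$ is $\pm x$, and $x\in F_0$ or $x\in\sqrt f\,F_0$. The parity of the coefficients at the $P_i'$ shows that $I$ is empty or equal to $\{2,\ldots,N\}$. Hence the quotient of $\Cl(F)$ by the image of $\Cl(F_0)$ has $2$-rank at least $N-2$, and $h_2\geq 2^{N-2}$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BST} M. Bhargava, A. Shankar, T. Taniguchi, F. Thorne, J. Tsimerman and Y. Zhao, Bounds on 2-torsion in class groups of number fields and integral points on elliptic curves, \emph{J. Amer. Math. Soc.} 33 (2020), 1087--1099. Numbering as in arXiv:1701.02458.

\bibitem{BoKi} D. W. Boyd and H. Kisilevsky, On the exponent of the ideal class groups of complex quadratic fields, \emph{Proc. Amer. Math. Soc.} 31 (1972), 433--436.

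\bibitem{CCX} I. Cascudo, R. Cramer and C. Xing, Torsion limits and Riemann--Roch systems for function fields and applications, \emph{IEEE Trans. Inform. Theory} 60 (2014), 3871--3888. Numbering as in arXiv:1207.2936.

\bibitem{EV} J. S. Ellenberg and A. Venkatesh, Reflection principles and bounds for class group torsion, \emph{Int. Math. Res. Not.} 2007, Art. ID rnm002.

\bibitem{FSW} C. Frei, E. Sofos and M. Widmer, Some applications of the quasi-Riemann hypothesis to class groups and small generators of number fields, arXiv:2610.18491.

\bibitem{GHL} J. Gillibert, E. Hallouin and A. Levin, Counting rational points on elliptic and hyperelliptic curves over function fields, arXiv:2510.13292.

\bibitem{MM} M. L. Madan and D. J. Madden, The exponent of class groups in congruence function fields, \emph{Acta Arith.} 32 (1977), 183--205.

\bibitem{Re} R. Re, The rank of the Cartier operator and linear systems on curves, \emph{J. Algebra} 236 (2001), 80--92.

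\bibitem{Ro} M. Rosen, \emph{Number Theory in Function Fields}, Graduate Texts in Mathematics 210, Springer, 2002.

\bibitem{RS} H.-G. R\"uck and H. Stichtenoth, A characterization of Hermitian function fields over finite fields, \emph{J. Reine Angew. Math.} 457 (1994), 185--188.

\bibitem{Se} J.-P. Serre, Sur le nombre des points rationnels d'une courbe alg\'ebrique sur un corps fini, \emph{C. R. Acad. Sci. Paris S\'er. I Math.} 296 (1983), 397--402.

\bibitem{St} H. Stichtenoth, \emph{Algebraic Function Fields and Codes}, 2nd ed., Graduate Texts in Mathematics 254, Springer, 2009.

\bibitem{Ts} M. A. Tsfasman, Some remarks on the asymptotic number of points, in \emph{Coding Theory and Algebraic Geometry}, Lecture Notes in Mathematics 1518, Springer, 1992, 178--192.

\bibitem{TV} M. A. Tsfasman and S. G. Vl\u{a}du\c{t}, Asymptotic properties of zeta-functions, \emph{J. Math. Sci.} 84 (1997), 1445--1467.

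\bibitem{We} P. J. Weinberger, Exponents of the class groups of complex quadratic fields, \emph{Acta Arith.} 22 (1973), 117--124.

\bibitem{TK} \emph{Real quadratic fields whose tame kernel has order divisible by a given prime}, preprint, arXiv:2612.43747.

\end{thebibliography}

\end{document}
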